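\documentclass{amsart}
\usepackage{amssymb}

\def \bR{\mathbb{R}}
\def \bN{\mathbb{N}}
\def \bZ{\mathbb{Z}}
\def \bQ{\mathbb{Q}}
\def \cA{\mathcal{A}}
\def \cB{\mathcal{B}}
\def \cC{\mathcal{C}}
\def \cI{\mathcal{I}}
\def \cR{\mathcal{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Fact}[Th]{Fact}
\newtheorem*{Def}{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}

\begin{document}
\title[Between one successor and second order arithmetic]{Expansions of the real line between one successor and second order arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
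An expansion of $(\bR,<,+)$ that orders a dense set with order type $\omega$ is known to define the monadic second order theory of one successor. We prove that it either defines second order arithmetic or comes from a numeration system. In the second case the digits generate a group of finite rank, and every bounded set built from the definable compact sets is recognized by a finite automaton after a local recoding of the digits. It follows that every decidable expansion of $(\bR,<,+,x\mapsto \pi x)$ is geometrically tame.
\end{abstract}
\maketitle

This paper describes the expansions of $(\bR,<,+)$ that are too complicated for tame geometry but too weak for second order arithmetic. A definable set is \textbf{$\omega$-orderable} if it is finite or has a definable ordering of type $\omega$. A \textbf{dense $\omega$-order} is an $\omega$-orderable subset of $\bR$ that is dense in some interval. Hieronymi and Walsberg \cite{HW18} showed that a dense $\omega$-order always produces a definable copy of $\cB=(\mathcal P(\bN),\bN,\in,+1)$, and the absence of such an order has since become the basic assumption of tame geometry over $(\bR,<,+)$ (see \cite{FHW,HW21}). Much less is known in its presence. Over the real field it makes $\bZ$ definable \cite{H10}. Over the additive group it is compatible with decidability, as shown by the expansions by the middle-thirds Cantor set \cite{BRW} and by the two subgroups $\bZ$ and $\sqrt2\bZ$ \cite{H16}. These examples are built from numeration systems, and they owe their decidability to B\"uchi's theorem on $\cB$ \cite{Bu}. We prove a converse: the numeration system and the automata are always there, unless second order arithmetic is.\\

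\noindent Parameters are allowed in all definitions. Let $\cA=(\mathcal P(\bN),\bN,\in,+,\cdot)$. A structure \textbf{defines $\cA$} if some definable structure is isomorphic to $\cA$. No structure with a decidable theory defines $\cA$, because Robinson arithmetic is finitely axiomatized and essentially undecidable. The \textbf{rank} of a subgroup of $\bR$ is the dimension of its $\bQ$-linear span. Our central result is the following.

\begin{thmA}
Let $\cR$ be an expansion of $(\bR,<,+)$ that defines a dense $\omega$-order and does not define $\cA$. Then there is a dense subgroup $G$ of $\bR$ of finite rank such that $G\cap[0,1)$ is $\omega$-orderable, and every bounded $\omega$-orderable subset of $\bR$ lies in finitely many cosets of $G$. The group $G$ is unique up to commensurability.
\end{thmA}

\noindent \emph{Informally, an arbitrary dense $\omega$-order either yields second order arithmetic or conceals a group of finite expansions.} For the two examples above, $G$ is $\bZ[1/3]$ and $\bZ+\sqrt2\bZ$. The closest earlier statement is due to Balderrama and Hieronymi \cite[Lemma 3.7]{BH}: if $C,D\subseteq[0,1]$ are dense $\omega$-orders with $(C-C)\cap(D-D)=\{0\}$, then all compact sets are definable. Theorem A is also an analogue of the fact that word-automatic abelian groups have finite rank \cite{KNRS}, except that here no automaton is given.

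\subsection*{Automata} A \textbf{numeration system} is a sequence $U=(U_n)_{n\in\bN}$ of finite subsets of $\bR$ such that $\sum_n\max_{u\in U_n}|u|<\infty$ and every element of $[0,1)$ has the form $\sigma(x)=\sum_n x_n$ with $x\in\Omega:=\prod_nU_n$. We apply $\sigma$ to $\Omega^k=\prod_nU_n^k$ coordinatewise. Let $\Sigma$ be a finite alphabet. A map $\pi:\Omega^k\to\Sigma^{\bN}$ is a \textbf{local code} if each letter $\pi(x)_i$ depends only on the digits $x_n$ with $n$ in a finite set $F_i$, and each $n$ lies in only finitely many $F_i$. A set $X\subseteq[0,1)^k$ is \textbf{$U$-regular} if there are a local code $\pi$ and a B\"uchi automaton that accepts $\pi(x)$ exactly when $\sigma(x)\in X$. Thus each digit is eventually remembered only through the state of the automaton.

\begin{thmB}
Let $\cR$ be an expansion of $(\bR,<,+)$ by compact sets that defines a dense $\omega$-order. The following are equivalent.
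\begin{enumerate}
\item $\cR$ does not define $\cA$.
\item There is a numeration system $U$ such that every definable subset of every $[0,1)^k$ is $U$-regular.
\item Every bounded definable set is a boolean combination of $D_\Sigma$ sets.
\item Every definable set is Borel.
\end{enumerate}
The digits in $(2)$ can be taken from the group $G$ of Theorem A.
\end{thmB}

\noindent \emph{Informally, the definable sets either stop at the level of B\"uchi's quantifier elimination or leave the Borel hierarchy.} Here $D_\Sigma$ is the definable version of $F_\sigma$. If $\cR$ is any structure as in Theorem A, then Theorem B applies to its reduct generated by $<$, $+$ and the definable compact sets. Since local codes are arbitrary, regularity of a single set says much less than recognizability in a fixed base. The point of (2) is that it holds for all definable sets. We do not claim that $\cR$ is decidable or interpretable in $\cB$, and we do not treat unbounded closed sets. For related maximality properties of $\cB$, see Elgot and Rabin \cite{ER} and Boja\'nczyk, Kelmendi, Stefa\'nski and Zetzsche \cite{BKSZ}.

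\subsection*{The groups that occur} Finite rank is the only restriction on $G$.

\begin{thmC}
A dense subgroup $H$ of $\bR$ has finite rank if and only if $H\cap[0,1)$ has an ordering $\prec$ of type $\omega$ such that $(\bR,<,+,H\cap[0,1),\prec)$ does not define $\cA$.
\end{thmC}

\noindent The choice of ordering matters. By Hieronymi and Tychonievich \cite{HT}, the structure $(\bR,<,+,\bZ,\alpha\bZ,\beta\bZ)$ defines multiplication whenever $1,\alpha,\beta$ are linearly independent over $\bQ$.

\subsection*{Scalar multiplication} A dense $\omega$-order together with multiplication by uncountably many scalars defines every compact set \cite{FHW,HW21}. To obtain $\cA$, a single scalar is enough.

\begin{thmD}
Let $\cR$ and $G$ be as in Theorem A. The real numbers $\alpha$ such that $x\mapsto\alpha x$ is definable on $[0,1]$ form a number field, whose degree divides the rank of $G$. In particular, if $\alpha$ is transcendental, then no decidable expansion of $(\bR,<,+,x\mapsto\alpha x)$ defines a dense $\omega$-order.
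\end{thmD}

\noindent \emph{Informally, in the presence of one transcendental scalar, decidability implies geometric tameness.} For instance, in such a decidable expansion every continuous definable function $\bR\to\bR$ is, for each $k$, of class $C^k$ on a dense open set \cite[Theorem B]{HW21}.

Theorem D is sharp. Every real number field is generated by a Pisot number $\beta$ \cite[Chapter I]{Sa}, and the sets recognizable in base $\beta$ form a decidable expansion of $(\bR,<,+)$ (see \cite{Fr,CLR}). This expansion defines multiplication by $\beta$, and its finite $\beta$-expansions in $[0,1)$ form a dense $\omega$-order.

\subsection*{Local patterns} The \textbf{pattern} of $X\subseteq\bR^k$ at $y$ is the germ of $X-y$ at $0$.

\begin{thmE}
Let $\cR$ and $G$ be as in Theorem A, and let $X\subseteq\bR^k$ be compact and definable. There is $C\in\bN$ such that $X$ has at most $C$ patterns at the points of each coset of $G^k$.
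\end{thmE}

\noindent Applied to the graph of a $C^1$ function, this shows that the derivative takes finitely many values on a dense set, and so is constant. That special case is contained in \cite[Theorem F]{HW21}. Section 5 gives applications to Cantor sets and to nowhere smooth functions.

\subsection*{Notations and Terminology} We use the maximum norm on $\bR^k$. Two sets have the same \textbf{germ} at $y$ if they agree on a neighbourhood of $y$. A bounded set is $\boldsymbol{D_\Sigma}$ if it is the union of a definable family $(X_t)_{t>0}$ of compact sets that grows as $t$ decreases.

A set is \textbf{small} if it is bounded and $\omega$-orderable. A bounded set $Q$ is small if and only if it is the union of a definable family $(Q[t])_{t>0}$ of finite sets that grows as $t$ decreases. Indeed, given the ordering, let $Q[t]$ be the longest initial segment whose points are pairwise at distance at least $t$. Given the family, order $Q$ by decreasing value of $\sup\{t:q\in Q[t]\}$ and break ties lexicographically, as in \cite[Lemma 3.1]{HW18}. Hence small sets are closed under definable subsets, finite unions, products, and bounded images under definable maps.

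\section{Counting germs}

In this section and the next, $\cR$ is an expansion of $(\bR,<,+)$ that defines a dense $\omega$-order and does not define $\cA$. Using finitely many translates of a bounded piece of that order, we obtain a small set $D$ that is dense in $[0,1]$ and satisfies $\{0,1\}\subseteq D\subseteq[0,1]$. Let $\prec$ be a definable ordering of $D$ of type $\omega$. The following is what the proof of \cite[Theorem A]{HW18} establishes.

\begin{Fact}\label{fact:HW}
There are an infinite definable $E\subseteq D$ and a definable family of subsets of $E$ in which every subset of $E$ occurs exactly once.
\end{Fact}

\noindent We identify $(E,\prec)$ with $(\bN,<)$. So every subset of $\bN$ is definable, and we may quantify over such subsets. Any infinite subset of $\bN$ can serve as the copy of $\bN$ instead. Its enumeration by $E$ need not be definable, and we never assume that it is.

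Let $D_n=\{0,1\}\cup\{d\in D:d\preceq n\}$. Let $\rho_n$ be the least and $\mu_n$ the greatest distance between consecutive points of $D_n$. Both tend to $0$. Every small set $Q$ is the union of a definable increasing sequence $(Q_n)_{n\in\bN}$ of finite sets, for example the sets $Q[\rho_n]$.

Our only source of arithmetic is the following lemma, which is in the tradition of \cite{ER}.

\begin{Lem}\label{lem:arith}
There is no definable family $\Theta$ of binary relations on $\bN$ with the following property: for each $r\geq1$, every equivalence relation with at most $r$ classes on a finite subset of $\{r,r+1,\dots\}$ is the restriction of a member of $\Theta$.
\end{Lem}

\begin{proof}
Suppose $\Theta$ exists. Partition the positive integers into consecutive intervals $I_1,I_2,\dots$ with $|I_r|=r$. Then $\min I_r\geq r$, and the set of left endpoints is definable. If $r<n$ and $J\subseteq I_n$, then $|J|=r$ if and only if $\theta\cap(I_r\times J)$ is a bijection from $I_r$ to $J$ for some $\theta\in\Theta$. So we can express that $I_n$ is the disjoint union of two sets of sizes $|I_r|$ and $|I_s|$. This defines addition on the set of left endpoints, regarded as a copy of the positive integers.

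Fact \ref{fact:HW} supplies the power set of this copy. Now $r$ divides $n$ if and only if $n$ belongs to every set that contains $r$ and is closed under adding $r$. Since $\operatorname{lcm}(n,n+1)=n^2+n$, squaring and hence multiplication are definable. Thus $\cR$ defines $\cA$, a contradiction.
\end{proof}

\noindent The next proof stores information in the errors of best approximations, a device that goes back to \cite{H10,HT}.

\begin{Prop}\label{prop:classes}
Let $Q\subseteq\bR^k$ be small, and let $(\sim_a)$ be a definable family of equivalence relations on $Q$. There is $C$ such that, for all $a$ and all $y\in\bR^k$, at most $C$ classes of $\sim_a$ have $y$ in their closure.
\end{Prop}

\begin{proof}
Suppose not. For each $r\geq1$ choose $a_r$, $y_r$ and distinct classes $K_{r,1},\dots,K_{r,r}$ of $\sim_{a_r}$ that have $y_r$ in their closure. Fix a definable ordering of $Q$ of type $\omega$.

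We construct $n_0<n_1<\cdots$ and positive reals $\epsilon_i$. Given $n_i$, pick $q_{i,r,s}\in K_{r,s}$ with $\|q_{i,r,s}-y_r\|<\rho_{n_i}/4$, for all $1\leq s\leq r\leq i$. Choose $\epsilon_i<\rho_{n_i}/4$ so small that each of these finitely many points is the first element of $Q$ in its own $\epsilon_i$-neighbourhood. Then choose $n_{i+1}$ with $2\mu_{n_{i+1}}<\epsilon_i$.\\

\noindent For $c\in[0,1]$ put $t_n(c)=c-\max(D_n\cap[0,c])$. We claim:
\begin{itemize}
\item[$(*)$] if $J_i\subseteq(0,\rho_{n_i})$ is an open interval of length $\epsilon_i$ for each $i\leq m$, then there is $c$ such that $t_{n_i}(c)\in J_i$ for all $i\leq m$.
\end{itemize}
Start with $d_0=0$. The interval $d_i+J_i$ is longer than $2\mu_{n_{i+1}}$, so it contains two consecutive points of $D_{n_{i+1}}$. Let $d_{i+1}$ be the smaller one. Then $d_{i+1}+J_{i+1}\subseteq d_i+J_i$, and any $c\in d_m+J_m$ satisfies $(*)$.\\

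\noindent For $y\in\bR^k$ and $c,c'\in[0,1]^k$, let $g(n;y,c,c')$ be the first element of $Q$, if there is one, in the box
\[
\prod_{j=1}^k\Big(y_j-\frac{\rho_n}2+t_n(c_j),\ y_j-\frac{\rho_n}2+t_n(c'_j)\Big).
\]
Let $F\subseteq\{r,r+1,\dots\}$ be finite and let $s:F\to\{1,\dots,r\}$. Take $y=y_r$. By $(*)$ we can choose $c$ and $c'$ so that, for each $i\in F$, the box for $n_i$ contains $q_{i,r,s(i)}$ and lies in its $\epsilon_i$-neighbourhood. Then $g(n_i;y_r,c,c')=q_{i,r,s(i)}$ for all $i\in F$. Hence the relations
\[
g(n;y,c,c')\sim_a g(n';y,c,c')
\]
between $n$ and $n'$, with parameters $a,y,c,c'$, contradict Lemma \ref{lem:arith} for the copy $\{n_0,n_1,\dots\}$ of $\bN$.
\end{proof}

\begin{Cor}\label{cor:germs}
Let $P$ and $Q\subseteq\bR^k$ be small. Let $(Z_{a,p})$ be a definable family of subsets of $Q$, where $p\in P$ and $a$ ranges over any definable set. There is $C$ such that, for all $a$ and all $y\in\bR^k$, the sets $Z_{a,p}$ with $p\in P$ have at most $C$ germs at $y$.
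\end{Cor}

\begin{proof}
Write $q\sim_{a,n}q'$ if $q$ and $q'$ belong to the same sets $Z_{a,p}$ with $p\in P_n$. Let $C_0$ be the bound from Proposition \ref{prop:classes}. The relation $\sim_{a,n}$ has finitely many classes, so some neighbourhood of $y$ meets at most $C_0$ of them. Each $Z_{a,p}$ with $p\in P_n$ is a union of classes, so these sets have at most $2^{C_0}$ germs at $y$. This bound does not depend on $n$.
\end{proof}

\section{Proof of Theorem A}

We first construct the group, then use it to build a numeration system, and finally use the numeration system to bound the rank. Call a subset of $\bR$ \textbf{locally small} if its intersection with every bounded interval is small.

\begin{Lem}\label{lem:group}
There is a dense locally small subgroup of $\bR$.
\end{Lem}

\begin{proof}
Write $y\approx y'$ if $D$ has the same pattern at $y$ and at $y'$. In this proof, ``class'' refers to this definable equivalence relation on $\bR$. It has the following properties.
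\begin{itemize}
\item[(a)] If $y\approx y'$, then $y+t\approx y'+t$ for all $t$ sufficiently close to $0$.
\item[(b)] If $y\in[0,1]$ and $y\approx y'$, then $y'-y\in D-D$.
\item[(c)] Every small $P\subseteq\bR$ meets only finitely many classes.
\end{itemize}
Here (a) is immediate and (b) follows from the density of $D$. For (c), apply Corollary \ref{cor:germs} to the subsets $D-p$ of $D-P$.

By (c), the intersection of $D$ with some class is somewhere dense. So there is $y_0\in D$ whose class is dense in a neighbourhood of $y_0$. Let $\Gamma=\{t:y_0+t\approx y_0\}$ and $\Gamma_\epsilon=\Gamma\cap(-\epsilon,\epsilon)$. Then $0\in\Gamma\subseteq D-D$, and $\Gamma$ is dense near $0$. From (a) we get:
\begin{itemize}
\item[(d)] For every $t\in\Gamma_\epsilon$ there is $\eta>0$ such that $t+\Gamma_\eta\subseteq\Gamma_\epsilon$.
\end{itemize}

\noindent Let $\cC(z,\epsilon)$ be the set of classes that meet $z+\Gamma_\epsilon$. It is finite by (c), so it has a constant value $\cC(z)$ for all sufficiently small $\epsilon$. Note that $\cC(z)$ contains the class of $z$. The sets
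\[
B_{\kappa,m}=\{z\in(0,1):|\cC(z)|=|\cC(z,1/m)|=\kappa\}\qquad(\kappa,m\geq1)
\]
cover $(0,1)$. They are Borel, because $\Gamma$ is countable and each set $\{z:z+t\approx z+t'\}$ is open. So some $B_{\kappa,m}$ is comeager in an open interval $V\subseteq(0,1)$. Let $\Lambda$ be the countable group generated by $D$. Choose $b\in V$ with $(b+\Lambda)\cap V\subseteq B_{\kappa,m}$, and put
\[
Y=\{z\in V:\cC(z)=\cC(b)\}.
\]
This set is definable. By (b) it is contained in $b+\Gamma+D-D$, so it is a small subset of $b+\Lambda$.\\

\noindent Fix $\epsilon>0$ less than $1/m$ and less than half the length of $V$. Suppose $z,z'\in(b+\Lambda)\cap V$ and $z'-z\in\Gamma_\epsilon$. By (d) we have $\cC(z')\subseteq\cC(z,\epsilon)=\cC(z)$. Both sets have $\kappa$ elements, so $\cC(z')=\cC(z)$.

Let $H$ be the group generated by $\Gamma_\epsilon$. It is dense. Any two points of $V$ that differ by an element of $H$ are joined by finitely many steps from $\pm\Gamma_\epsilon$. We can order these steps so as to stay in $V$: as long as steps of both signs remain, take one directed towards the midpoint of $V$. It follows that $Y':=Y+H$ satisfies $Y'\cap V=Y$. Every bounded interval is covered by finitely many translates of $V$ by elements of $H$, so $Y'$ is locally small.

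Finally let $G=\{t\in\bR:Y'+t=Y'\}$. This is a group with $H\subseteq G\subseteq Y'-b$. Since $V+H=\bR$, we have $t\in G$ if and only if $(Y'+t)\cap V=Y$. For $t$ in a bounded interval this condition is definable. So $G$ is locally small.
\end{proof}

\begin{Lem}\label{lem:cosets}
Let $G$ be a dense locally small subgroup of $\bR$. Every small $P\subseteq\bR$ lies in finitely many cosets of $G$. Every dense locally small subgroup $G'$ is commensurable with $G$.
\end{Lem}

\begin{proof}
Let $I$ be a bounded open interval containing $P$. The pattern of $G\cap I$ at $p\in P$ determines the coset $p+G$, since the cosets are dense and pairwise disjoint. Corollary \ref{cor:germs} gives the first claim.

In particular $G'\cap[0,1]$ meets finitely many cosets of $G$. Hence $G\cap G'$ has infinitely many points in $[-1,1]$ and is dense. So each of its cosets in $G'$ meets $[0,1]$, and it has finite index in $G'$. By symmetry it has finite index in $G$.
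\end{proof}

\noindent Fix a dense locally small subgroup $G$.

\begin{Lem}\label{lem:numeration}
After passing to an infinite subset of $\bN$, there are definable sequences $(\delta_n)$ of positive reals and $(U_n)$ of finite sets such that:
\begin{enumerate}
\item $\delta_0=1$, $\delta_{n+1}\leq\delta_n/2$ and $0\in U_n\subseteq G\cap[0,\delta_n)$;
\item $y-\max(U_n\cap[0,y])<\delta_{n+1}$ for all $y\in[0,\delta_n)$;
\item the map $x\mapsto(\sum_nx_{2n},\sum_nx_{2n+1})$ identifies $\Omega=\prod_nU_n$ with a definable subset of $[0,2]^2$, and both $x_n$ and $\sum_{i\leq n}x_i$ are definable functions of $(x,n)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $G\cap[0,2]$ as the union of a definable increasing sequence $(G_m)$ of finite sets that contain $0$. We choose $m_0<k_0<m_1<k_1<\cdots$. Put $\delta_0=1$, let $\delta_{n+1}$ be the greatest length of a component of $[0,2]\setminus G_{m_n}$, and let $U_n=G_{m_n}\cap[0,\delta_n)$. Taking each index large enough in turn, we arrange that
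\begin{itemize}
\item $\delta_{n+1}\leq\delta_n/2$,
\item $U_n+U_{n-2}+U_{n-4}+\cdots\subseteq G_{k_n}$,
\item distinct points of $G_{k_n}$ are more than $2\delta_{n+2}$ apart.
\end{itemize}
Then (1) and (2) hold. From now on $\{m_0,m_1,\dots\}$ is our copy of $\bN$. The map $m_n\mapsto k_n$ is definable because the two sequences interlace.

Let $x\in\Omega$ have image $(y_0,y_1)$, and put $s_n=x_n+x_{n-2}+\cdots$ and $s_{-1}=s_{-2}=0$. Since $x_{n+2}+x_{n+4}+\cdots\leq2\delta_{n+2}$, we have
\[
s_n=\max\big(G_{k_n}\cap[0,y_{n\bmod2}]\big),\qquad x_n=s_n-s_{n-2},\qquad\sum_{i\leq n}x_i=s_n+s_{n-1}.
\]
Conversely, take any $(y_0,y_1)\in[0,2]^2$ and define $s_n$ and $x_n$ by the first two formulas. Then $s_{2n}\to y_0$ and $s_{2n+1}\to y_1$. So $(y_0,y_1)$ is in the image of $\Omega$ exactly when $x_n\in U_n$ for all $n$. This proves (3).
\end{proof}

\noindent Each $y\in[0,1)$ has a \textbf{greedy expansion} $\gamma(y)\in\Omega$, given by
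\[
r_n(y)=y-\sum_{i<n}\gamma(y)_i,\qquad\gamma(y)_n=\max\big(U_n\cap[0,r_n(y)]\big).
\]
By (2) we have $0\leq r_n(y)<\delta_n$. So $\sigma(\gamma(y))=y$, and $U=(U_n)$ is a numeration system. The displayed conditions single out $\gamma(y)$ in $\Omega$, so $\gamma$ and $(n,y)\mapsto r_n(y)$ are definable. Note that $r_{n+1}(y)$ is determined by $r_n(y)$. Moreover, for each $n$ the interval $[0,1)$ splits into finitely many intervals $[\alpha,\beta)$, with $\alpha\in U_0+\dots+U_{n-1}$, on each of which the first $n$ digits are constant and $r_n(y)=y-\alpha$.

\begin{Lem}\label{lem:carries}
There is $C$ such that for every finite $B\subseteq G\cap(-\frac13,\frac13)$ there is $n$ with
\[
|r_n(y+B)|\leq C\qquad\text{for all }y\in[\tfrac13,\tfrac23).
\]
\end{Lem}

\begin{proof}
Let $r_n^+$ and $r_n^-$ be the one-sided limits of $r_n$. For $y\in[\frac13,\frac23]$ and $b\in G\cap(-\frac13,\frac13)$ put
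\[
Z^\pm_{y,b}=\{(\delta_n,\,r_n^\pm(y+b)-y):n\in\bN\}.
\]
These are subsets of the small set $\{\delta_n:n\in\bN\}\times(G\cap[-2,2])$, and each is a sequence converging to $(0,-y)$. For a fixed sign, $Z^\pm_{y,b}$ and $Z^\pm_{y,b'}$ have the same germ at this point exactly when $r_n^\pm(y+b)=r_n^\pm(y+b')$ for all large $n$. Corollary \ref{cor:germs} therefore gives $C$ such that, for every $y$, every finite $B$ and either sign,
\begin{equation}\label{eq:pointwise}
|r_n^\pm(y+B)|\leq C\qquad\text{for all sufficiently large }n.
\end{equation}

Suppose the lemma fails for this $C$ and some $B$. Then the sets
\[
W_n=\{y\in[\tfrac13,\tfrac23):|r_n(y+B)|>C\}
\]
are nonempty and decreasing, and each is a finite union of half-open intervals. Let $y$ be in all their closures. Each $W_n$ contains an interval $(y,y+\eta)$ or $(y-\eta,y)$. As the sets decrease, one side works for all $n$. Close to $y$ on that side, each of the maps $z\mapsto r_n(z+b)$ with $b\in B$ is a translation. So their limits at $y$ from that side take more than $C$ values, for every $n$. This contradicts \eqref{eq:pointwise}.
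\end{proof}

\noindent Lemma \ref{lem:carries} amounts to a bound on asymptotic dimension in the sense of Gromov. We convert it into a bound on rank with Lebesgue's covering theorem \cite[Theorem IV.2]{HuW}: if a $d$-dimensional cube is covered by finitely many closed sets, none of which meets two opposite faces, then some $d+1$ of them have a common point.

\begin{proof}[Proof of Theorem A]
By Lemmas \ref{lem:group} and \ref{lem:cosets}, it remains to bound the rank of $G$. Let $C$ be as in Lemma \ref{lem:carries}, and let $g_0,\dots,g_d\in G$ be linearly independent over $\bQ$, with $0<g_0<\frac13$. We show that $d+1\leq C$.

For $z\in\bZ^d$, let $\varphi(z)$ be the element of $[\frac13,\frac13+g_0)$ that is congruent to $\sum_{i=1}^dz_ig_i$ modulo $g_0\bZ$. By independence, $\varphi(z')-\varphi(z)$ determines $z'-z$. The differences $\varphi(z')-\varphi(z)$ with $z'-z\in\{0,1\}^d$ form a finite set $B\subseteq G\cap(-\frac13,\frac13)$. Take $n$ for this $B$ from Lemma \ref{lem:carries}, and give $z$ the colour $r_n(\varphi(z))$.

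Each set $z+\{0,1\}^d$ carries at most $C$ colours. If $z$ and $z'$ have the same colour, then $\varphi(z')-\varphi(z)$ is a difference of two elements of the finite set $U_0+\dots+U_{n-1}$. Hence the colour classes have uniformly bounded diameter.

For each colour, form the union of the cubes $z+[-\frac12,\frac12]^d$ with $z$ of that colour. These closed sets cover $\bR^d$ and have uniformly bounded diameter. By Lebesgue's theorem for a sufficiently large cube, some point lies in $d+1$ of them. The centres of the unit cubes that contain this point lie in a single set $z+\{0,1\}^d$. Thus $d+1\leq C$.
\end{proof}

\section{Proof of Theorem B}

Up to and including Proposition \ref{prop:regular}, we keep the assumptions and the numeration system of Section 2. We use two classical facts. The languages accepted by B\"uchi automata are closed under boolean operations \cite{Bu}. For each such language there is a deterministic finite automaton such that membership of a sequence depends only on the set of states that its run visits infinitely often \cite{McN}.

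\begin{Def}
A set $Y\subseteq\Omega^k$ is \textbf{definably regular} if there are a local code $\pi$, with $\pi(x)_i$ a definable function of $(x,i)$, and a B\"uchi automaton that accepts $\pi(x)$ exactly when $x\in Y$.
\end{Def}

\noindent A product of two local codes is local, so the definably regular sets are closed under boolean operations. They are also closed under permuting, identifying and adding variables. In constructing a code we may specify letters only on an infinite subset of $\bN$, filling the other positions with a blank that the automaton ignores.

A \textbf{word on $[m,m')$} is an element of $\prod_{m\leq n<m'}U_n^k$. We allow $m=m'$. We represent a word by $(\delta_m,\delta_{m'})$ followed by the point of $\bR^{2k}$ that represents its extension by zeros. The set of all words is then small, and restriction and concatenation are definable. A word starting at $m$ has norm between $\delta_m$ and $2\delta_m$. So \emph{two sets of words have the same germ at $0$ if and only if they agree on all words that start sufficiently late.} We give $\Omega^k$ the compact product topology.

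\begin{Lem}\label{lem:closed}
Every closed definable $Y\subseteq\Omega^k$ is definably regular.
\end{Lem}

\begin{proof}
We use a relative version of the Myhill--Nerode equivalence. Let $T$ be the set of finite initial segments of elements of $Y$. For $x\in\Omega^k$ and a word $p$ on $[0,m)$, let $Z_{x,p}$ be the set of words $v$ that start at some $m'\geq m$ and satisfy
\[
p\cdot x|_{[m,m')}\cdot v\in T.
\]
For words $p,p'$ on $[0,m)$ and $m'\geq m$, write $p\equiv_{x,m'}p'$ if $Z_{x,p}$ and $Z_{x,p'}$ contain the same words starting at $m'$. This relation depends only on $x|_{[m,m')}$, and it becomes coarser as $m'$ grows. By Corollary \ref{cor:germs} there is $C$ such that, for each $x$ and $m$, it has at most $C$ classes when $m'$ is large. By compactness of $\Omega^k$, for each $m$ a single $m'$ works for all $x$.

Choose $0=m_0<m_1<\cdots$ such that, for all $x$ and $t$, the words on $[0,m_t)$ fall into at most $C$ classes under $\equiv_{x,m_{t+1}}$. Call them the classes of stage $t$, and number them in the order of their lexicographically least members. Appending $x|_{[m_t,m_{t+1})}$ induces a map from the classes of stage $t$ to those of stage $t+1$. The class of $p$ also determines whether $p\cdot x|_{[m_t,m_{t+1})}\in T$. Let the letter at position $m_t$ record this map and these truth values.

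The letter comes from a fixed finite alphabet, is definable, and depends only on $x|_{[m_t,m_{t+2})}$. An automaton reading these letters can keep track of the class of $x|_{[0,m_t)}$ and check that $x|_{[0,m_{t+1})}\in T$ for all $t$. As $Y$ is closed, this holds exactly when $x\in Y$.
\end{proof}

\begin{Lem}\label{lem:projection}
If $Y\subseteq\Omega^k\times\Omega$ is definably regular, then so is its projection to $\Omega^k$.
\end{Lem}

\begin{proof}
Fix a code $\pi$ and an automaton for $Y$, with states $1,\dots,N$. Let $F_i$ be the set of positions at which a change of digits can change the $i$th letter. Put
\[
a_i=\min\Big(\{i\}\cup\bigcup_{j\geq i}F_j\Big),\qquad b_i=1+\max\Big(\{i\}\cup\bigcup_{j\leq i}F_j\Big).
\]
These sequences are definable, nondecreasing and unbounded. The intervals $[a_i,b_i)$ cover $\bN$, and the $i$th letter depends only on the digits in $[a_i,b_i)$.

A \emph{vertex of layer $i$} is a triple $(i,s,v)$, where $s$ is a state and $v$ is a word on $[a_i,b_i)$ for the last factor $\Omega$. It is \emph{accepting} if $s$ is, and \emph{initial} if $i=0$ and $s$ is initial. Given $x\in\Omega^k$, draw an edge from $(i,s,v)$ to $(i+1,s',v')$ if $v$ and $v'$ agree on their common domain and the automaton can pass from $s$ to $s'$ on the $i$th letter determined by $x$ and $v$. The words along an infinite path from layer $0$ glue to an element of $\Omega$. So $x$ is in the projection if and only if some infinite path from an initial vertex contains infinitely many accepting vertices.\\

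\noindent Let $p$ be in layer $i$ and $q$ in layer $j>i$. Put $w_x(p,q)=0$ if there is no path from $p$ to $q$. Put $w_x(p,q)=2$ if some such path contains an accepting vertex other than $p$, and $w_x(p,q)=1$ otherwise. This function is definable, because a path is described by an element of $\Omega$ and $N$ subsets of $\bN$. For $p,p'$ in layer $i$, write $p\equiv_{x,j}p'$ if $w_x(p,q)=w_x(p',q)$ for all $q$ in layer $j$. This relation depends only on $x|_{[a_i,b_j)}$. It becomes coarser as $j$ grows, since longer paths pass through layer $j$.

Represent $(i,s,v)$ by $(\delta_i,s\delta_i,v)$. Then the vertices form a small set, and they tend to $0$ as the layer tends to infinity. Apply Corollary \ref{cor:germs} to the sets $\{q:w_x(p,q)\geq e\}$, for $e=1$ and for $e=2$. We obtain $C$ such that, for each $x$ and $i$, layer $i$ has at most $C$ classes under $\equiv_{x,j}$ when $j$ is large. By compactness there are $0=i_0<i_1<\cdots$ such that, for all $x$ and $t$, layer $i_t$ has at most $C$ classes under $\equiv_{x,i_{t+1}}$. Call them the classes of stage $t$, and number them as before.

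For classes $A$ and $A'$ of stages $t$ and $t+1$, put
\[
M_t(A,A')=\max\{w_x(p,q):p\in A,\ q\in A'\}.
\]
Let the letter at position $i_t$ be the matrix $M_t$. For $t=0$ it also lists the classes that contain an initial vertex. This is a definable local code, since the letter depends only on the digits of $x$ in $[a_{i_t},b_{i_{t+2}})$.

A B\"uchi automaton can test whether there are classes $A_t$ of stage $t$ such that $A_0$ contains an initial vertex, $M_t(A_t,A_{t+1})\geq1$ for all $t$, and $M_t(A_t,A_{t+1})=2$ for infinitely many $t$. A path witnessing that $x$ is in the projection yields such classes. Conversely, given the classes, take an initial $p_0\in A_0$ and choose $p_{t+1}\in A_{t+1}$ attaining the maximum in $M_t(A_t,A_{t+1})$. The value $w_x(p,p_{t+1})$ is the same for all $p\in A_t$, so $w_x(p_t,p_{t+1})=M_t(A_t,A_{t+1})$. Joining the $p_t$ gives the required path.
\end{proof}

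\noindent Let $\mathcal S$ be an expansion of $(\bR,<,+)$ by bounded sets. Let $\cI(\mathcal S)$ be the structure on $[0,1)$ whose basic relations are $a\leq b$, $a+b=c$, $a+b=c+1$, and the sets $(X-z)\cap[0,1)^k$, where $X\subseteq\bR^k$ is one of the added sets and $z\in\bZ^k$. We need a standard observation.

\begin{Lem}\label{lem:split}
Every $\mathcal S$-definable subset of $\bR^k$ is a finite union of sets $A+B$, with $A$ definable in $\cI(\mathcal S)$ and $B\subseteq\bZ^k$.
\end{Lem}

\begin{proof}
Under the bijection $\bR\cong[0,1)\times\bZ$ these sets are finite unions of rectangles. So they are closed under boolean operations, products and projections. They include all singletons, the order, the graph of addition and the added sets.
\end{proof}

\noindent Let $\cR^c$ be the expansion of $(\bR,<,+)$ by all compact sets definable in $\cR$. It still defines a dense $\omega$-order, because $\{(d,\rho_n):n\in E,\ d\in D_n\}\cup([0,1]\times\{0\})$ is compact.

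\begin{Prop}\label{prop:regular}
Every $X\subseteq[0,1)^k$ definable in $\cR^c$ is $U$-regular and is a boolean combination of sets that are $D_\Sigma$ in $\cR$.
\end{Prop}

\begin{proof}
The map $\sigma:\Omega\to[0,2]$ is continuous and definable. By Lemma \ref{lem:closed}, the preimages of $[0,1)$, of singletons, and of the basic relations of $\cI(\cR^c)$ are definably regular. Since the image of $\sigma$ contains $[0,1)$, taking preimages of subsets of $[0,1)^k$ commutes with projection. Lemmas \ref{lem:projection} and \ref{lem:split} and induction on formulas now show that $\sigma^{-1}(X)$ is definably regular.

Take a deterministic automaton for it. Then $\sigma^{-1}(X)$ is a boolean combination of sets $Y=\bigcup_nY_n$, where $Y_n$ consists of those $x$ for which the run on $\pi(x)$ avoids a given state after time $n$. The sequence $(Y_n)$ is definable and increasing, and its members are closed. As $X=\gamma^{-1}(\sigma^{-1}(X))$, it suffices to consider $\gamma^{-1}(Y)$.

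For $J\subseteq\{1,\dots,k\}$, let $S$ be the set of $y\in[0,1)^k$ such that $y_j\in G$ exactly when $j\in J$. These finitely many sets partition $[0,1)^k$. Each is a boolean combination of $D_\Sigma$ sets, because $G\cap[0,1]$ is small. Let $S_n$ consist of the $y\in S$ with $y_j\in(G\cap[0,1])_n$ for all $j\in J$. Then $S_n$ is closed in $S$. The restriction of $\gamma$ to $S_n$ is continuous, since the greedy expansion of a real number is continuous at every point outside $G$. Therefore
\[
\gamma^{-1}(Y)\cap S=S\cap\bigcup_n\cl\big(\gamma^{-1}(Y_n)\cap S_n\big),
\]
and the union on the right is $D_\Sigma$.
\end{proof}

\begin{Lem}\label{lem:borel}
An expansion of $(\bR,<,+)$ in which every definable set is Borel does not define $\cA$.
\end{Lem}

\begin{proof}
Otherwise, let $h:P\to2^{\bN}$ be the bijection on the set sort of a copy of $\cA$. The sets $\{p:n\in h(p)\}$ are definable, so $h$ is a Borel map. Let $A\subseteq2^{\bN}$ be analytic and not Borel. Then $A$ is definable in $\cA$, so $h^{-1}(A)$ is Borel. Hence the complement of $A$ is analytic too, contradicting Suslin's theorem \cite[14.11]{Ke}.
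\end{proof}

\begin{proof}[Proof of Theorem B]
Proposition \ref{prop:regular} shows that (1) implies (2) and (3). If $X$ is $U$-regular, then $\sigma^{-1}(X)$ is Borel, because local codes are continuous. If this holds for $X$ and for $[0,1)^k\setminus X$, then both sets are analytic, hence Borel. Every definable set is a countable union of translates of definable subsets of $[0,1)^k$. So each of (2) and (3) implies (4). Finally, (4) implies (1) by Lemma \ref{lem:borel}.
\end{proof}

\section{Proof of Theorem C}

A dense subgroup $H$ of $\bR$ is generated by $H\cap[0,1)$. So if an ordering as in Theorem C exists, then $H$ has finite rank by Theorem A.

Conversely, let $H$ be dense of rank $r$. Choose an additive map $h\mapsto h^*$ from $H$ to $\bR^{r-1}$ such that $h\mapsto(h,h^*)$ sends a maximal independent subset of $H$ to a basis of $\bR^r$. Each finitely generated subgroup of rank $r$ then becomes a lattice on which the first coordinate is injective. The vector $h^*$ will play the part that Galois conjugates play in Pisot numeration. We give $\bR^0$ volume $1$.

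\begin{Lem}\label{lem:lattice}
Let $L$ be such a lattice, and let $A\subseteq\bR^{r-1}$ be bounded. There are $\delta>0$ and a symmetric convex body $W\supseteq A$ such that $K=[-\delta,\delta]\times W$ satisfies $K+L=\bR^r$ and $L\cap\frac1{2r}K=\{0\}$.
\end{Lem}

\begin{proof}
Every $K$ of this form with $K+L=\bR^r$ has volume at least the covolume of $L$. Choose one whose volume is less than twice the infimum. Put $\lambda=1/(2r)$, and suppose that $(t,u)\in L\cap\lambda K$ is nonzero. We may assume $t>0$. Let $W(s)=W+[-s,s]u$ and $K'=[-t,t]\times W(\delta/t)$. Then $K\subseteq K'+\bZ(t,u)$, so $K'+L=\bR^r$.

By Fubini's theorem, $\vol W(s)$ is an affine function of $s\geq0$. Since $W(s)\subseteq(1+\lambda s)W$, its slope is at most $(r-1)\lambda\vol W$. Therefore
\[
\vol K'\leq\Big(\frac t\delta+(r-1)\lambda\Big)\vol K\leq r\lambda\vol K=\frac12\vol K,
\]
contradicting the choice of $K$.
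\end{proof}

\begin{proof}[Proof of Theorem C]
Put $\delta_0=1$. We choose an increasing sequence of finitely generated subgroups $H_n$ of rank $r$ with union $H$. For each $H_n$ we choose $K_n=[-\delta_{n+1},\delta_{n+1}]\times W_n$ as in Lemma \ref{lem:lattice}, such that
\[
W_n\supseteq W_0+\dots+W_{n-1}+[-n,n]^{r-1}\qquad\text{and}\qquad\delta_{n+1}\leq\delta_n/2.
\]
To secure the inequality, take $h\in H$ with $0<h<\delta_n/(4r)$ and require that $h\in H_n$ and $2rh^*\in W_n$. Then $(h,h^*)\notin\frac1{2r}K_n$ forces $\delta_{n+1}<2rh$.

Let $U_n=\{h\in H_n:|h|\leq2\delta_n,\ h^*\in W_n\}$, a finite set. If $|y|\leq\delta_n$, the covering property of $K_n$, applied to $(y,0)$, gives $h\in U_n$ with $|y-h|\leq\delta_{n+1}$. So each $y\in[0,1]$ has an expansion $x\in\Omega=\prod_nU_n$ with $|y-\sum_{i<n}x_i|\leq\delta_n$ for all $n$. If $y\in H$, this remainder itself belongs to $U_n$ for large $n$. Thus the elements of $H\cap[0,1)$ are exactly the points of $[0,1)$ with a finitely supported expansion. Order them by the least $n$ such that some expansion vanishes from position $n$ on, and break ties by size. This ordering $\prec$ has type $\omega$.\\

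\noindent Call a subset of $\Omega^k$ \emph{simple} if it is accepted by a B\"uchi automaton through a code whose $n$th letter depends only on the $n$th digits. Simple sets are Borel and are closed under boolean operations. They are also closed under projection: replace the $n$th letter by the set of letters obtained as the omitted digit varies, and let the automaton guess a member. Singletons are simple. So are the conditions that $x$ has finite support, and that $x$ vanishes on every final segment on which $z$ does.

We claim that the relation $\sigma(x)+\sigma(x')\leq\sigma(z)+\sigma(z')$ is simple. Let
\[
c_n=\sum_{i\leq n}(x_i+x_i'-z_i-z_i')\in H_n.
\]
Then $c_n^*\in8W_n$, and the remaining terms of the series add up to at most $16\delta_{n+1}$ in absolute value. If $|c_n|>16\delta_{n+1}$, the sign of $c_n$ decides the inequality. Otherwise $(c_n,c_n^*)\in16K_n$. The translates of $\frac1{4r}K_n$ by lattice points are disjoint, so $16K_n$ contains at most $(64r+1)^r$ lattice points. Number them for each $n$. The automaton stores either a verdict or the number of $c_n$, and the $n$th letter tells it how to update this information. If no verdict is ever reached, the two sides are equal. This proves the claim.

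Let $\mathcal S=(\bR,<,+,H\cap[0,1),\prec)$. By the above, $\sigma^{-1}(X)$ is simple for every basic relation $X$ of $\cI(\mathcal S)$, and hence for every $X$ definable in $\cI(\mathcal S)$. Such an $X$ and its complement are analytic, so $X$ is Borel. Lemmas \ref{lem:split} and \ref{lem:borel} show that $\mathcal S$ does not define $\cA$.
\end{proof}

\section{Scalars and local patterns}

\begin{proof}[Proof of Theorem D]
Let $F$ be the set of $\alpha$ such that $x\mapsto\alpha x$ is definable on $[0,1]$, and hence on every bounded interval. It is a subring of $\bR$ that contains $\bQ$. If $\alpha\in F$ is nonzero, then $\alpha G$ is a dense locally small subgroup. By Lemma \ref{lem:cosets} it is commensurable with $G$, so multiplication by $\alpha$ preserves the span $\bQ G$. For any nonzero $g\in G$, the map $\alpha\mapsto\alpha g$ therefore embeds $F$ in the finite-dimensional space $\bQ G$. So $F$ is a number field. As $\bQ G$ is a vector space over $F$, the degree of $F$ divides the rank of $G$.
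\end{proof}

\begin{proof}[Proof of Theorem E]
Let $X\subseteq[-R,R]^k$. Every coset of $G^k$ has a representative $y\in[0,1]^k$. The pattern of $X$ at $y+g$ is empty unless $g$ lies in the small set $P=G^k\cap[-R-1,R+1]^k$. With $(\delta_n)$ as in Lemma \ref{lem:numeration}, put
\[
Z_g=\{(q,\delta_n):q\in G^k\cap[-1,2]^k,\ n\in\bN,\ \dist(q,X-g)<\delta_n\}\qquad(g\in P).
\]
A point $z$ near $y$ lies in $X-g$ if and only if $(z,0)$ is in the closure of $Z_g$. So the germ of $Z_g$ at $(y,0)$ determines the pattern of $X$ at $y+g$. Now apply Corollary \ref{cor:germs}.
\end{proof}

\noindent We close with two consequences whose statements do not involve $\omega$-orders.

\begin{Cor}
Suppose that one of the following holds.
\begin{enumerate}
\item $X\subseteq\bR$ is a Cantor set such that some sum $X+\dots+X$ has interior, and $P$ is the set of endpoints of its complementary intervals.
\item $X$ is the graph of a continuous $f:[0,1]\to\bR$ which, for some $k$, is $C^k$ on no interval, and $P\subseteq X$ is the set of points that lie over strict local extrema of $f$.
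\end{enumerate}
If $(\bR,<,+,X)$ does not define $\cA$, then $P$ spans a finite-dimensional vector space over $\bQ$, and $X$ has only finitely many patterns at the points of $P$.
\end{Cor}

\begin{proof}
In case (1), only finitely many complementary intervals are longer than a given $t>0$. So $P$ is small. It is dense in $X$, so some sum $P+\dots+P$ is a dense $\omega$-order.

In case (2), for each $t>0$ only finitely many points are strict extrema on their $t$-neighbourhood. So $P$ is again small. There is a dense $\omega$-order, since otherwise $f$ would be $C^k$ on a dense open set by \cite[Theorem B]{HW21}.

In both cases Theorem A puts $P$ into finitely many cosets of $G$ or of $G^2$, and Theorem E applies.
\end{proof}

\end{document}
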